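# The Green function of the planar stochastic heat equation converges to the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the logarithm of the Green function of the Wick-ordered heat equation with planar white noise has GUE Tracy–Widom fluctuations and converges to the directed landscape. This holds for every fixed mass above a constant, with no weak noise limit. The model is undirected and invariant under all isometries of the plane. The proof rests on a stability theorem: near the directed landscape, the only symmetric local perturbations that survive rescaling are changes of three constants.

## 1. Introduction and main results

The directed landscape is expected to govern long distances in random planar media, including media with no preferred direction. We prove this for one such medium.

Let $\xi$ be white noise on $\mathbb R^2$, constant in time. Quastel, Ramírez and Virág (2022), QRV below, solved the Wick-ordered equation
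$$\partial_tu=\tfrac12\Delta u+u\,\xi,\qquad u(\cdot,0)=\delta_p$$
for all times. Given an orthonormal basis $(\mathrm e_j)$ of bounded functions, their solution is
$$u_p(q,t)=\frac{e^{-|q-p|^2/2t}}{2\pi t}\lim_{n\to\infty}E\exp\sum_{j\le n}\Big(m_j\langle \mathrm e_j,\xi\rangle-\tfrac12m_j^2\Big),\qquad m_j=\int_0^t\mathrm e_j(B(s))\,ds,$$
where $E$ averages over a Brownian bridge $B$ from $p$ to $q$. Integrating out time gives an object that depends on two points of the plane only.

**Definition 1.** The **Green function** with mass $\mu>0$ is $G_\mu(p,q)=\int_0^\infty e^{-\mu t}u_p(q,t)\,dt$.

This is the partition function of an undirected polymer of arbitrary length, and $-\log G_\mu$ plays the role of a random distance. Its law is invariant under all isometries.

**Theorem 2.** *There is $\mu_0<\infty$, and there are constants $\gamma_\mu,\sigma_\mu>0$ for $\mu\ge\mu_0$, such that*
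$$\frac{\log\big(2\mu\,G_\mu(p,q)\big)+\gamma_\mu|p-q|}{\sigma_\mu|p-q|^{1/3}}\ \xrightarrow{\ d\ }\ TW\qquad\text{as }|p-q|\to\infty,$$
*where $TW$ has the GUE Tracy–Widom law. The same holds when $\mu\ge\mu_0$ varies, provided $|p-q|\mu^{-3/2}\to\infty$. As $v=\sqrt{2\mu}\to\infty$, we have $\gamma_\mu=v+(\frac1{24}+o(1))v^{-3}$ and $\sigma_\mu\sim2^{-1/3}/v$.*

**Theorem 3.** *Fix $\mu\ge\mu_0$ and let $\chi=\sqrt{2\sigma_\mu/\gamma_\mu}$. As $n\to\infty$, the finite-dimensional distributions of*
$$\frac{\log G_\mu\big((\chi n^{2/3}x,ns),(\chi n^{2/3}y,nt)\big)+\gamma_\mu n(t-s)}{\sigma_\mu n^{1/3}},\qquad s<t,$$
*converge to those of the directed landscape $\mathcal L(x,s;y,t)$.*

QRV obtained the KPZ equation from $u$ at time $N$ and distance $N^{3/2}$. They conjectured Tracy–Widom fluctuations at distance $N^\kappa$ for $\kappa$ in some interval below $3/2$. The mass $\mu$ corresponds to the speed $\sqrt{2\mu}$, so Theorem 2 covers the Laplace-transformed version of the whole range $1<\kappa<3/2$. It also covers $\kappa=1$ at every large fixed speed, where no parameter tends to zero. We do not prove the fixed-time conjecture itself, which would also require control of the duration of the polymer. We also do not treat small $\mu$.

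For large $\mu$ the model is close to the KPZ equation, and hence to the landscape, over a long but finite range of scales. The difficulty is to show that it stays close. Theorem 5 says that the distance to the landscape contracts once the time constant, the height unit and the width unit are readjusted. We prove it by compactness: a failure would produce a linearized perturbation of the landscape, and we show that these form a space of dimension three. Theorem 5 does not involve the heat equation.

### 1.1. History

For rotation-invariant models at fixed parameters, the known results are bounds and scaling relations. See Wüthrich (1998) for Brownian motion in a Poissonian potential, and Basu, Sidoravicius and Sly (2023, 2026) and Armstrong and Bou-Rabee (2026) for first passage percolation. We know of no earlier limit law in this setting. Izem et al. (2025) discuss KPZ fluctuations of planar Green functions from the physics side.

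The landscape was constructed by Dauvergne, Ortmann and Virág (2022), and Wu (2023) proved that the KPZ equation converges to it.

Several ideas below are borrowed. Exchanging time slabs one at a time is due to Dauvergne and Zhang (2024); an earlier Lindeberg argument for polymers is Krishnan and Quastel (2018). Testing against densities with respect to the invariant measure and reversing time follows Quastel and Sarkar (2023). The compactness scheme is that of Avellaneda and Lin (1987) in homogenization. Randomized shifts come from Shamov (2016) and QRV, and we use fractional moments as in Comets and Vargas (2006).

### 1.2. Structure of the article

Section 2 states the stability theorem and extracts linearized perturbations. Section 3 classifies them and proves the theorem. Section 4 cuts and glues the undirected polymer. Section 5 runs the induction over scales, and Section 6 deduces Theorems 2 and 3.

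## 2. Perturbations of the directed landscape

### 2.1. The stability theorem

A *kernel* is an upper semicontinuous function $K(x,y)$ on $\mathbb R^2$. Products are max-plus products: $fK(y)=\sup_x[f(x)+K(x,y)]$, and likewise for $Kg$, $KK'$ and the number $fKg$. Random factors in a product are independent. If $K$ has duration $t$, put $\hat K(x,y)=t^{-1/3}K(t^{2/3}x,t^{2/3}y)$.

Write $L_t$ for a copy of $\mathcal L(\cdot,0;\cdot,t)$. For $\theta\in\mathbb R^3$ let
$$L^\theta_t(x,y)=\theta_0t+e^{\theta_1}L_t(e^{\theta_2}x,e^{\theta_2}y).$$

For $R\ge1$, let $\mathcal C_R$ be the set of upper semicontinuous $f:\mathbb R\to[-\infty,\infty)$ with $f(x)\le R-|x|^{1/4}/R$. It is compact under local convergence of hypographs. Let $\|\cdot\|$ be the norm of $L^1(0,\infty)$, and define
$$P_K(f,g)(a)=\mathbb P(fKg\le a),\qquad d(K,K')=\sup_{R\ge1}R^{-20}\sup_{f,g\in\mathcal C_R}\|P_K(f,g)-P_{K'}(f,g)\|.$$
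The norm on the right is the Wasserstein distance between $(fKg)_+$ and $(fK'g)_+$.

**Definition 4.** Fix $C_0,c_0>0$ and let $\psi(u)=\min(u^2,|u|/\varepsilon)$. An **$\varepsilon$-model** is a family of random kernels $M_t$ of durations $t=2^{-j}\in[\varepsilon,1]$ with the following properties. The last three are required for $t\le1/2$ and $\ell,R\ge1$.

- **(M1)** The laws are invariant under exchanging $x$ and $y$, and under shifting both by a lattice of mesh at most $\varepsilon$.
- **(M2)** $d(\hat M_{2t},\widehat{M_tM_t'})\le\varepsilon$, where $M_t'$ is an independent copy.
- **(M3)** With probability at least $1-C_0e^{-\ell^{c_0}}$, we have $\hat M_t(x,y)\le\ell-\frac9{10}\psi(x-y)$ for all $|x|\le1$ and all $y$. For each fixed $x,y$ with $|x-y|\le1/\varepsilon$, the same probability bound holds for $\hat M_t(x,y)\ge-\ell-\frac{11}{10}(x-y)^2$.
- **(M4)** Let $I_i\subset[-R,R]$ be intervals at mutual distance at least $\ell$. Then $M_t$ can be coupled with mutually independent copies $M_t^i$ so that, with probability at least $1-C_0Re^{-c_0\ell}$,
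$$|\hat M_t\vee(-c_0\ell)-\hat M^i_t\vee(-c_0\ell)|\le\varepsilon\quad\text{on }I_i^2\text{ for every }i.$$

**Theorem 5 (Stability).** *There is $C_1=C_1(C_0,c_0)$, and for every $\eta>0$ there is $k$, such that the following holds. Let $\delta\le1/k$, and let $M$ be a $\delta^k$-model with*
$$d(\hat M_t,L_1)\le\delta\,t^{-1/100}\qquad\text{for all }t\le1/2.\tag{1}$$
*Then $d(M_1,L_1^\theta)\le\eta\delta$ for some $\theta$ with $|\theta|\le C_1\big(d(\hat M_{1/2},L_1)+\eta\delta\big)$.*

### 2.2. Properties of the landscape

**(F1)** The field $L_1(x,y)+(x-y)^2$ is stationary on $\mathbb R^2$ and symmetric in law. Its marginal is $TW$, and $\log\mathbb P(TW>a)\sim-\frac43a^{3/2}$. Its Hölder-$\frac13$ norm on a unit square has an exponential tail. Also $\hat L_t\overset d=L_1$ and $L_sL_t\overset d=L_{s+t}$ (Dauvergne, Ortmann and Virág, 2022).

**(F2)** For small $\theta$, the family $L^\theta$ is an $\varepsilon$-model for every $\varepsilon$, with uniform constants. Only (M4) needs an argument. In Poissonian last passage percolation, form the $i$th copy by resampling the points outside the strip over the $\ell/2$-neighbourhood of $I_i$. Passage times and geodesics converge to those of $\mathcal L$ (Dauvergne and Virág, 2021); take a joint subsequential limit. By Corollary 10.7 of Dauvergne, Ortmann and Virág (2022), with the required probability all paths from $I_i$ to $I_i$ that move $\ell/4$ away from $I_i$ have length below $-c\ell$. Larger values therefore agree.

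**(F3)** Let $\mathbf W$ be the law of two-sided Brownian motion of variance $2$, with $f(0)$ distributed by Lebesgue measure. If $f$ has density $\Phi$ with respect to $\mathbf W$, then $fL_s$ has density
$$\rho(h)=\mathbb E\,\Phi\big(-((-h)L_s)\big).\tag{2}$$
Indeed, counting measure times simple random walk is invariant for the TASEP height function, and the reversed process is the negative of a TASEP. Formula (2) follows by the convergence theorem of Matetski, Quastel and Remenik (2021).

**(F4)** Let $V$ be $L_1(\cdot,y)$ plus an independent standard Brownian motion. Uniformly in $y$ and $\eta\le 1$,
$$\mathbb P\Big(\sup_{[0,\eta^2]}V\ge\sup_{[-1,1]}V-\eta\Big)\le C\eta^{3/2}.$$
For Brownian motion with any drift this probability is $O(\eta^{7/4})$. If the drift exceeds $\log(1/\eta)$, compare with the values at $\pm1$; otherwise use gambler's ruin on both sides. The increments of $V$ on $[-1,1]$ have a density in every $L^p$ with respect to such a motion (Calvert, Hammond and Hegde, 2023, Theorem 1.1).

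**(F5)** If $f,g$ are finite at only finitely many points, then $\mathbb P(fL_tg\le a)$ is smooth in $t$, $a$ and the finite values of $f,g$. It is a Fredholm determinant built from finitely many Airy and heat kernels (Matetski, Quastel and Remenik, 2021; see also Quastel and Remenik, 2022, Section 1.1). By scaling, $P_{L_1^\theta}(f,g)(a)$ is then smooth in $(\theta,a)$.

**Lemma 6.** *If $g_n\to g\not\equiv-\infty$ in $\mathcal C_R$, then $g_nL_t\to gL_t$ in total variation on every compact interval $I$.*

*Proof.* Condition on the first half of the time interval, after which the profiles are continuous and converge locally uniformly. Up to an event of small probability, only a compact interval $I'$ of starting points matters. After scaling and translating, we may thus assume that $t=1$, that $I,I'\subset[1,\infty)$, and that $g_n\to g$ uniformly on $I'$.

Let $\mathcal A$ be the parabolic Airy line ensemble. By Sarkar and Virág (2021, Section 3), with probability tending to one as $m\to\infty$,
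$$L_1(x,y)=\max_{i\le m}\big(A_i(x)+\mathcal A[(0,i)\to(y,1)]\big),\qquad x\in I'\cap\mathbb Q,\ y\in I.$$
Here brackets denote last passage values, and $A_i(x)\le L_1(x,0)$ is determined by $\mathcal A$ on $(-\infty,0]$. Condition on that part of $\mathcal A$. The increments of the top $m$ lines are then locally absolutely continuous with respect to independent Brownian motions (Corwin and Hammond, 2014).

So $g_nL_1$ is the top particle of $m$ motions, each reflected off the one below, with initial positions converging to those for $g$. By the occupation formula there is $s\in(0,1)$ at which the particles for $g$ are almost surely distinct. Condition up to $s$ as well.

For small $\eta$, with high probability no particles meet during $[s,s+\eta]$, for all large $n$. On that interval, add to each driving line the constant drift that cancels the discrepancy of its particle. The two systems then agree after time $s+\eta$. The drifts tend to zero, so by the Cameron–Martin theorem they change the law of the driving lines by $o(1)$ in total variation. ∎

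### 2.3. Locality

For the rest of this section, fix a sequence of models satisfying (1), with $k\to\infty$, $\delta\to0$ and $\varepsilon=\delta^k$. The parameters $R,1/t,\ell$ are at most a fixed power of $1/\delta$. Estimates are claimed for large $k$, with constants independent of $k$. Errors of the form $\varepsilon$ times a power of these parameters are then smaller than every power of $\delta$, and we drop them. *Negligible* means $O(\ell^{-q})$ for every $q$.

Let $\Delta_t=P_{M_t}-P_{L_t}$. By (M2), and by rescaling (1),
$$\Delta_{2t}(f,g)=\mathbb E\Delta_t(fM_t,g)+\mathbb E\Delta_t(f,L_tg),\tag{3}$$
$$\|\Delta_t(f,g)\|\le\delta t^{-7}R^{20}\qquad(f,g\in\mathcal C_R,\ t\le1/2).\tag{4}$$
Iterating (3) writes $\Delta_1(f,g)$ as a sum of $1/t$ terms $\mathbb E\Delta_t(f_t,g_t)$, one for each *branch*. The *descendant* $(f_t,g_t)$ is obtained by attaching one kernel of each duration $\frac12,\frac14,\dots,t$.

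Let $\Lambda(K)$ be the least $\Lambda\ge1$ with $\hat K(x,y)\le\Lambda\log^{2/c_0}(3+|x|)-\frac9{10}\psi(x-y)$ everywhere. By (M3) it has a stretched exponential tail. A *path* is a choice of points in a supremum $fK_1\cdots K_ng$, where deterministic quadratic factors are allowed. For $f,g\in\mathcal C_R$, a path that reaches distance $z$ from the origin pays at least $cz^{1/4}/R-C$, and its possible gain is polylogarithmic in $z$. This has two consequences.

First, descendants lie in $\mathcal C_{\Lambda R}$, where $\Lambda$ has uniformly bounded moments. So rare events can be discarded using (4) and Cauchy–Schwarz.

Second, suppose that $R\le\ell^p$ and that each factor of duration $t$ has $\Lambda(K)\le\sqrt\ell\,t^{-1/20}$. Then paths of value at least $-\ell$ stay in a window of size polynomial in $\ell$, on which
$$K(x,y)\le Ct^{1/3}\Lambda(K)\log^C(\ell/t)-\tfrac9{10}(x-y)^2/t.\tag{5}$$
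No other paths will matter.

For a pair $(f,g)$ at scale $t$ put
$$m_t(\beta)=0\vee\sup_{x,y}\big[f(x)+g(y)-\beta(x-y)^2/t\big].$$
Its *level* is $m_t=m_t(\frac{11}{10})$, and its *excess* is $e_t=m_t(\frac12)-m_t$. A small excess means that steep steps do not pay.

**Lemma 7.** *Let $f,g\in\mathcal C_R$ and $\ell^{-p}\le t\le R^{-20}$, and fix a branch. Off a negligible event, the descendants satisfy $e_t\le\ell t^{1/3}$, and $m_{s/2}\ge m_s-\ell s^{1/3}$ for all $s>t$.*

*Proof.* Attach a kernel of duration $s/2$. By (5), and by minimizing the sum of two parabolas,
$$m_{s/2}(\tfrac12)\le m_s(\tfrac9{14})+\ell^{2/3}s^{1/3}.$$
Apply the lower bound of (M3) along the straight segment joining a maximizing pair for $m_s$. This gives $m_{s/2}\ge m_s-\ell^{2/3}s^{1/3}$.

Now $m_s(\beta)$ is convex in $\beta$, and $\frac9{14}=\frac{16}{21}\cdot\frac12+\frac5{21}\cdot\frac{11}{10}$. Hence
$$e_{s/2}\le\tfrac{16}{21}e_s+2\ell^{2/3}s^{1/3}.$$
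Since $\frac{16}{21}<2^{-0.39}$ and $e_1\le2R$, we get $e_t\le2Rt^{0.39}+C\ell^{2/3}t^{1/3}$. ∎

Call $(x,y)$ *relevant* at scale one if $f(x)+g(y)-\frac9{10}(x-y)^2\ge m_1-\ell$. The restriction of a function to an interval is $-\infty$ outside it. In the next lemma it is essential that the error is proportional to $\delta$.

**Lemma 8 (Cutting).** *Let $f,g\in\mathcal C_{\ell^p}$ have $e_1\le\ell$. Let $I_i\subset[-\ell^p,\ell^p]$ be closed intervals at mutual distance at least $\ell^2$, such that all relevant pairs lie in $\bigcup I_i^2$. Let $f^i,g^i$ be the restrictions to $I_i$, and put*
$$\Delta^\otimes_1=\prod_iP_{M_1}(f^i,g^i)-\prod_iP_{L_1}(f^i,g^i).$$
*For $0\le b\le(m_1-\ell)_+$ and every $q$,*
$$\|\Delta_1(f,g)-\mathbf 1_{[b,\infty)}\Delta^\otimes_1\|\le C_{p,q}\,\delta\,\ell^{-q}.$$

By rescaling, the lemma also holds at scale $t$, with $\delta t^{-1/100}$ in place of $\delta$.

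*Proof.* The quantity $\Delta^\otimes$ satisfies (3), with an independent kernel attached for each $i$. Run both recursions down the same branch. At step $j$, couple the attached kernel $K$ with its copies $K^i$ by (M4), using the $\ell^2/3$-neighbourhoods of the $I_i$. Call step $j$ *good* if three conditions hold:

- the coupling succeeds;
- $\Lambda(K)$ and all $\Lambda(K^i)$ are at most $\sqrt\ell\,2^{j/20}$;
- when $m_1>0$, the lower bound of (M3), with error $\sqrt\ell\,2^{j/20}$, holds for $K$ along the straight segment joining a maximizing pair for $m_1$.

Step $j$ is bad with probability $O((2^j\ell)^{-q})$ for every $q$. Stop at the first bad step and bound both systems by (4). Summed over $j$ and the $2^j$ branches, these terms contribute $\delta$ times a negligible amount.

Otherwise stop when $2^{-j}\le\delta$. Fill the remaining gap, once with $M$ and once with $L$, coupling as before. A bad step now has probability smaller than every power of $\delta/\ell$, so it can be ignored.

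It remains to compare the two systems when all steps are good. Let $V$ and $V_i$ be their optimal values. A path from $x$ to $y$ has *energy* $\mathcal E=\sum(\text{step})^2/\text{duration}\ge(x-y)^2$. By (5), in either system its value is at most
$$f(x)+g(y)-\tfrac9{10}\mathcal E+\tfrac{\ell}{10}\ \le\ m_1+e_1-\tfrac25\mathcal E+\tfrac\ell{10}.\tag{6}$$
So a path of value at least $m_1-\ell/5$ has relevant endpoints and energy $O(\ell)$. It stays within $O(\sqrt\ell)$ of one $I_i$, and each of its steps has weight at least $-C\ell$. By the coupling, it has the same value in both systems.

If $m_1>0$, the straight path gives $V\ge m_1-\ell/10$. If $m_1=0$, then $b=0$. In both cases $V\vee0=b\vee\max_iV_i$, so these terms cancel. ∎

### 2.4. The effect of one slab

**Lemma 9.** *For deterministic upper semicontinuous $f,g$ and integers $|j|\le\ell^p$, let*
$$X_j=\sup\{f(x)+L_1(x,y)+g(y):x\in[j,j+1],\ |x-y|\le\ell\}.$$
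*Off a negligible event, uniformly in $f,g$, at most $\ell^{14}$ of the finite $X_j$ are within $1$ of their maximum.*

*Proof.* Let $c_j$ be the same supremum with $-(x-y)^2$ in place of $L_1$. Then $X_j-c_j$ stochastically dominates $TW$. The following hold uniformly in $a$, up to negligible additive errors:

- $\mathbb P(X_j-c_j\ge a)\le\ell^3\,\mathbb P(TW\ge a-1)$, by (F1) and a grid of mesh $\ell^{-1/2}$;
- $\mathbb P(TW\ge a-2)\le\ell\,\mathbb P(TW\ge a)$, by the tail asymptotics.

Hence $\mathbb P(X_j\ge a-1)\le\ell^4\,\mathbb P(X_j\ge a)$, up to a negligible error.

By (F2), we may treat the $X_j$ in one residue class modulo $\lfloor\ell^4\rfloor$ as independent. Let $a$ be the largest number with $\sum\mathbb P(X_j\ge a)\ge\ell$ over that class. If there is none, at most $\ell$ of them are finite. Otherwise some $X_j$ is at least $a$, off a negligible event. Applying the last inequality twice gives $\sum\mathbb P(X_j\ge a-1)\le2\ell^9$. By Chernoff's bound, at most $\ell^{10}$ members of the class reach $a-1$. ∎

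**Proposition 10.** *For $f,g\in\mathcal C_R$, $t\le R^{-20}\wedge\frac12$ and any branch, $\mathbb E\|\Delta_t(f_t,g_t)\|\le C\delta t^{3/10}$.*

*Proof.* We first prove the bound at a scale $u\le t/2$ whose last attached kernel is $L_u$. Let $\ell=u^{-\zeta}$ with $\zeta>0$ small, and rescale so that $u=1$. Go down to a dyadic scale $s\asymp\ell^{-4}$, and fix one of the $1/s$ branches. Then $g_s=KL_1g_2$, where $K$ is the product of the smaller kernels attached on that side. We discard negligible events throughout. By Lemma 7,
$$e_s\le\ell s^{1/3},\qquad e_2\le2\ell,\qquad m_s\ge m_2-C\ell.$$

Fill the gap with $\Pi(x,y)=-\frac9{10}(x-y)^2/s$. A pair that is relevant at scale $s$ extends to a path from $f_2$ to $g_2$ of value at least $m_s-\ell s^{1/3}$. This is within $2\ell s^{1/3}\le1$ of the optimal value. It is also at least $m_2-C\ell$, so the path has diameter $O(\sqrt\ell)$, as in (6).

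Apply Lemma 9 to $f_s\Pi K$ and $g_2$, which are independent of $L_1$. All relevant pairs then lie within $O(\sqrt\ell)$ of at most $\ell^{14}$ points.

In the units of scale $s$, we can therefore choose the intervals of Lemma 8 with total length at most $\ell^C$, where $C$ does not depend on $\zeta$. Let $b$ be the largest threshold that lemma allows. On each interval, $f^i(x)+g^i(y)-b\le2\ell+|I_i|^2$. After translating, and subtracting constants with sum $b$, the pair lies in $\mathcal C_{\ell^C}$.

Since $|\Delta^\otimes|\le\sum_i|\Delta(f^i,g^i)|$, Lemma 8 and (1) give the total bound $\ell^C\delta u^{1/3-1/100}$ in the original units. For small $\zeta$ this is at most $C\delta u^{3/10}$.

In general, expand $\Delta_t$ by (3), always continuing with the first term, down to scale $u\asymp(\delta t)^4$. Each second term is of the kind just treated. In the last remaining term, both $(f_uM_ug_u)_+$ and $(f_uL_ug_u)_+$ are within $Cu^{1/4}$ of $m_u$ in $L^1$, by Lemma 7 and (M3). ∎

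### 2.5. Compactness

**Definition 11.** A **linearized perturbation** is a family of maps $D_t$, for dyadic $t\le1$, from pairs $(f,g)$ to $L^1(0,\infty)$, with the following properties. Here $\hat D_t$ denotes $D_t$ in the units of scale $t$.

- **(D1)** $D_t$ is continuous on each $\mathcal C_R^2$, symmetric in $f,g$ and translation invariant. It satisfies $D_t(f+c,g)(a+c)=D_t(f,g)(a)$, and $\|\hat D_t\|\le Ct^{-1/100}R^{20}$ on $\mathcal C_R^2$.
- **(D2)** $D_{2t}(f,g)=\mathbb ED_t(fL_t,g)+\mathbb ED_t(f,L_tg)$.
- **(D3)** Under the assumptions of Lemma 8,
$$\Big\|\hat D_t(f,g)-\mathbf 1_{[b,\infty)}\sum_i\hat D_t(f^i,g^i)\prod_{j\ne i}P_{L_1}(f^j,g^j)\Big\|\le C_{p,q}\,t^{-1/100}\ell^{-q}.$$

Let $\mathcal V$ be the vector space of all maps $D_1$ that arise in this way.

**Proposition 12.** *Along a subsequence, $\Delta_1/\delta$ converges to an element of $\mathcal V$ in the weighted norm defining $d$.*

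*Proof.* Proposition 10 with $t\asymp R^{-20}$ gives $\|\Delta_1\|\le C\delta R^{14}$ on $\mathcal C_R^2$ for $R\le1/\delta$. For larger $R$, (M2) and (M3) give $\|\Delta_1\|\le CR+\varepsilon R^{20}$. So it suffices to work on a fixed $\mathcal C_R^2$.

We show that $\Delta_1/\delta$ is asymptotically equicontinuous in $g$, uniformly in $f$. At $g\equiv-\infty$ this follows from Lemma 8 with no intervals. Elsewhere, write
$$\Delta_1(f,g)=\sum_{t\le u\le1/2}\mathbb E\Delta_u(f_{2u},L_ug)+\mathbb E\Delta_t(f_t,g),\qquad f_u=fM_{1/2}\cdots M_u.$$
The last term is at most $C\delta t^{3/10}$. In each of the finitely many others, Lemma 8 lets us restrict both functions to a large fixed interval, at the cost of a small multiple of $\delta$. Lemma 6 and (4) then give equicontinuity. Equicontinuity in $f$ follows by symmetry.

Shifting $a$ is the same as shifting $g$. So the functions $\Delta_1(f,g)/\delta$ are also tight and equicontinuous under translation in $L^1$. By Kolmogorov–Riesz and Arzelà–Ascoli, a subsequence converges uniformly on each $\mathcal C_R^2$. The same applies at every dyadic scale.

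The limits satisfy (D1), and Lemma 8 gives (D3). By (1), $fM_t\to fL_t$ in law, since the laws of $hg$ for all $g$ determine the law of $h$. So (3) gives (D2). ∎

## 3. Linearized perturbations

### 3.1. The dimension bound

Between two Brownian profiles, a thin slab acts only on the excursions of their sum near its maximum. We will see that the rest of the picture senses such an excursion only through three moments of its displacement.

**Proposition 13.** $\dim\mathcal V\le3$.

*Proof.* Suppose that $D^1,\dots,D^4$ are linearized perturbations with independent $D^i_1$. Let $t\to0$ dyadically, and put $T=t^{-2/3}$ and $\ell=t^{-\zeta}$ with $\zeta$ small. Exponents in $\ell^C$ do not depend on $\zeta$. By (D1), we may regard $D_t(f,g)$ as a locally integrable function of $a\in\mathbb R$.

**Step 1: test measures.** Consider the functionals
$$\iint\phi(c)\phi(c')D_1(f_0,g_0)(-c-c')\,dc\,dc',$$
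where $f_0,g_0\in\mathcal C_R$ are continuous and real-valued, and $\phi$ is a smooth probability density on $[-1,1]$. These separate the points of $\mathcal V$. Choose four of them that form an invertible matrix with the $D^i_1$.

For each one, and for a large constant $Q$, we define a probability density $\Phi$ with respect to $\mathbf W$. Put $c=f(0)-f_0(0)$. Let $\Phi(f)$ be proportional to $\phi(c)$ times a smooth cutoff that imposes, at the points of $\ell^{-1}\mathbb Z$,
$$|f-c-f_0|\le1/Q\ \text{ on }[-Q,Q],\qquad f-c\le R+2-|x|^{1/4}/R\ \text{ on }[-3\ell,3\ell].$$
These conditions have Brownian probability at least $\ell^{-C}$. So $\Phi$ is a function of at most $\ell^C$ values $f(x_i)$, with supremum and Lipschitz constant at most $\ell^C$. Define $\Psi$ from $g_0$ in the same way.

Let $f,g$ be independent with densities $\Phi,\Psi$, and let $\bar f,\bar g$ be their restrictions to $[-3\ell,3\ell]$. Off a negligible event, these lie in a fixed $\mathcal C_{R'}$ and are close there to $f_0+c$ and $g_0+c'$. So for large $Q$, the four functionals
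$$\mathcal T_a(D)=\mathbb E\,D_1(\bar f,\bar g)(at^{1/3})$$
still form a matrix with bounded inverse, uniformly in small $t$ and $a\in(0,1)$.

We will find $a$ and a unit linear combination $D$ of the $D^i$, both depending on $t$, for which all four values $\mathcal T_a(D)$ tend to zero. This is a contradiction.

**Step 2: excursions.** By (D2),
$$D_1(\bar f,\bar g)=\sum\mathbb ED_t(\bar fL_s,L_{s'}\bar g),$$
where the sum is over $s\in t\mathbb Z\cap[0,1)$ and $s'=1-s-t$. Fix one term. The profiles $h^-=fL_s$ and $h^+=L_{s'}g$ are independent, with densities $\rho^\pm\le\ell^C$ given by (2).

We now use the units of scale $t$. Under $\mathbf W\otimes\mathbf W$, the processes $S=h^-+h^+$ and $Y=h^--h^+$ are independent Brownian motions of variance $4$. By (F1) and Gaussian tails, the following hold off a negligible event.

- On $[-2\ell T,2\ell T]$, the profiles $\bar fL_s$ and $L_{s'}\bar g$ agree with $h^-$ and $h^+$. Their increments over distance $u$ are at most $\ell^{1/10}(1+\sqrt u)$.
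- If $|x|$ or $|y|$ exceeds $\ell^{1/10}T$, then $\bar fL_s(x)+L_{s'}\bar g(y)\le-\sqrt T$.
- $S>-\ell^{1/5}\sqrt T$ on $[-\ell^{1/10}T,\ell^{1/10}T]$, while $S(\ell T)<-\ell^{1/5}\sqrt T$.
- At the point $-2\ell T$ we have $|h^\pm|\le\ell\sqrt T$ and $S<-3\ell$.

Restrict $\mathbf W\otimes\mathbf W$ to the last event. It then has mass $O(\ell^2)$.

Scan from $-2\ell T$ to the right. An *excursion* starts when $S$ hits $-3\ell$ and ends when $S$ next hits $-\ell^3$. We view it as the restricted pair $(h^-,h^+)$, shifted to start at $x=0$ with $Y=0$. The excursions are i.i.d., with a law $\mathsf n$. Call one *low* if $S\le2\ell$ on it. Call it *tame* if it is low, has length at most $\ell^7$, and has $|Y|\le\ell^4$. Low excursions that are not tame have negligible probability. Put
$$\bar D_a(\omega)=\hat D_t(\omega)(a)\mathbf 1\{\omega\text{ tame}\},\qquad\bar P_a(\omega)=P_{L_1}(\omega)(a)\mathbf 1\{\omega\text{ low}\}.$$

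Mark an excursion $\omega$ that starts at a point $x_*\in[-\ell T,\ell T]$. Let $\mathcal P$ be the product of $\bar P_a$ over all earlier excursions, and over the later ones until $S$ hits $-\ell^{1/5}\sqrt T$. We claim that, up to a negligible error in $L^1(0,1)$, our term of $\mathcal T_a(D)$ equals
$$U_s(a)=\int\sum_{\omega}\bar D_a(\omega)\,\mathcal P\,\rho^-\rho^+\,d\mathbf W\,d\mathbf W.\tag{7}$$

Indeed, the modulus of continuity shows that the excess is at most $\ell$ and that the excursions are $\ell^2$ apart. If all excursions in the window are low, every relevant pair lies within one of them, and (D3) applies with $b=0$. If some excursion is not low, the integrand in (7) vanishes. In that case (D3), with a single interval and $b=1$, shows that $\hat D_t$ is negligible on $(0,1)$.

By the strong Markov property, we can read (7) as an integral over the past, the marked excursion and the future, where the marked excursion is independent of the other two. If $\mathcal P\ne0$, then $S\le2\ell$ outside $\omega$ until the terminal hitting time. Call this event $\mathcal B$; it depends on $S$ only.

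An excursion is low with probability at most $1/2$, so the sum over pasts contributes a bounded factor. The future must go from $-\ell^3$ to $-\ell^{1/5}\sqrt T$ before reaching $2\ell$. Hence
$$\mathcal B\text{ has mass at most }\ell^CT^{-1/2}.\tag{8}$$

**Step 3: three moments.** By Markov's inequality, choose $a\in(0,1)$ at which all the errors in (7) are negligible and $\int|\bar D^i_a|\,d\mathsf n\le\ell^Ct^{-1/100}$ for each $i$.

Let $z(\omega)=(x,y)$ be the length of $\omega$ and its increment of $Y$. Let $\varpi$ be the image of the signed measure $\bar D_a\,\mathsf n$ under $z$. It does not depend on $s$ or on the test functional. Exchanging $h^-$ and $h^+$ reverses $Y$, so $\int y\,d\varpi=0$ by (D1). Choose the unit combination $D$ so that
$$\int d\varpi=\int x\,d\varpi=\int y^2\,d\varpi=0.\tag{9}$$

**Step 4: a short window has little influence.** Let $\ell^{10}\le w\le T$. After $\omega$, wait until $S$ hits $-\sqrt w$. The *$w$-piece* is the part of the path from then until $S$ leaves $(-\frac32\sqrt w,-\frac12\sqrt w)$. It meets no excursion. Its length and $Y$-increment form a vector $z_w$, independent of the exit side. The density of $z_w$ is
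$$p_w(x,y)=w^{-3/2}p(x/w,y/\sqrt w),$$
where $p$ is a Schwartz function.

Let $\mathcal R$ consist of the past, the exit side, and the future increments outside the $w$-piece. It determines $\mathcal P$. Let $\rho_w$ be $\rho^-\rho^+$ evaluated on the path that has been made linear from $x_*$ to the end of the $w$-piece. Both $\rho_w$ and $\rho_{4w}$ are functions of $\mathcal R$ and $z=z(\omega)+z_w$ alone. For $s,s'>0$ we claim
$$\int\mathcal P\sup_{z\in[0,\ell w]\times[-\ell\sqrt w,\ell\sqrt w]}|\rho_w-\rho_{4w}|\ \le\ \ell^CT^{-1/2}(w/T)^{5/4}(s\wedge s')^{-1/2}.\tag{10}$$

Let $Y^\circ$ be $Y$ with $\omega$ and the $w$-piece deleted. Given $S$, it is a Brownian motion. On $\mathcal B$, off a negligible set, the following hold for every $z$ in the box.

- The two interpolated paths agree outside an interval $W\subset[x_*,x_*+\ell^2w]$.
- On $W$ they differ by at most $\ell^3\sqrt w$, and both have $S\ge-3\sqrt w$.
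- On $[x_*-T,x_*+T]$, both have $S\le2\ell$ and $|Y-Y^\circ|\le\ell^3\sqrt w$.

By (2), $\rho^-$ is the expectation of a Lipschitz function of the suprema of $-h^-+L_s(\cdot,x_i)$. Such a supremum differs between the two paths only if one of them attains it in $W$. It then differs by at most $\ell^3\sqrt{w/T}$ in the original units.

Now $-h^-=-S/2-Y/2$, and on $W$ the term $-S/2$ is nearly at its *minimum*. So for the supremum to be attained in $W$, the process $-Y^\circ/2+L_s(\cdot,x_i)$ must come within $\ell^4\sqrt w$ of its maximum over $[x_*-T,x_*+T]$ at a point of $[x_*,x_*+\ell^2w]$. Given $S$, by (F4) this has probability at most
$$C\big(\ell^4\sqrt{w/T}\,s^{-1/3}\big)^{3/2}.$$
The same argument applies to $\rho^+$. Together with (8), this proves (10).

For tame $\omega$, the same proof bounds the integral of $\mathcal P|\rho^-\rho^+-\rho_w|$ by the right side of (10).

**Step 5: telescoping.** By (9) and Taylor's theorem, $\|\varpi*p_w\|_{L^1}\le\ell^Ct^{-1/100}w^{-3/2}$. The mass of $\varpi*p_w$ outside the box in (10) is negligible. So the contribution of $\rho_w-\rho_{4w}$ to (7) is
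$$\int\mathcal P\int(\rho_w-\rho_{4w})(\mathcal R,z)\,(\varpi*p_w)(z)\,dz=O\big(\ell^Ct^{-1/100}\,T^{-7/4}w^{-1/4}(s\wedge s')^{-1/2}\big).$$

Write $\rho^-\rho^+$ as a telescoping sum over $w=4^j\ell^{10}\le T$. The first term, $\rho^-\rho^+-\rho_{\ell^{10}}$, is bounded by Step 4. The last term, $\rho_w$ with $w\asymp T$, contributes $O(\ell^Ct^{-1/100}T^{-2})$ by (8). Thus
$$|U_s|\le\ell^Ct^{7/6-1/100}(s\wedge s')^{-1/2}.$$
For the two terms with $s\wedge s'=0$, (8) gives $|U_s|\le\ell^Ct^{1/3-1/100}$. Summing over the $1/t$ values of $s$, we get $|\mathcal T_a(D)|\le\ell^Ct^{1/6-1/100}$. This tends to zero when $\zeta$ is small. ∎

### 3.2. Proof of the stability theorem

**Lemma 14.** *For small $\theta$ we have $c|\theta|\le d(L_1^\theta,L_1)\le C|\theta|$. For $v\in\mathbb R^3$, the quotient $(P_{L_1^{sv}}-P_{L_1})/s$ converges in the weighted norm as $s\downarrow0$. Its limit $D^v$ lies in $\mathcal V$, and every element of $\mathcal V$ has this form.*

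*Proof.* The laws of $L_1^\theta(0,0)$ and $L_1^\theta(0,1)$ give the lower bound. The upper bound is clear in the direction of $\theta_0$.

Suppose it fails along a sequence $\theta\to0$ with $\theta_0=0$. Then $\delta=d(\hat L_t^\theta,L_1)$ does not depend on $t$, tends to zero by (F1), and satisfies $\delta\gg|\theta|$. Proposition 12 gives a continuous limit of norm one. By (F5) this limit vanishes on finitely supported pairs. These are dense, which is a contradiction.

Proposition 12 now shows that the difference quotients are precompact, with limit points in $\mathcal V$. By (F5), the limit is unique and linear in $v$. The lower bound makes $v\mapsto D^v$ injective, and Proposition 13 makes it onto. ∎

*Proof of Theorem 5.* Suppose the theorem fails for some $\eta$, and take a counterexample for each $k$. By Proposition 12 and Lemma 14, $\Delta_1/\delta\to D^v$ along a subsequence. With $\theta=\delta v$, we get $d(M_1,L_1^\theta)=o(\delta)$.

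Moreover, $c|\theta|\le d(M_1,L_1)+o(\delta)$. One step of (3) gives $d(M_1,L_1)\le Cd(\hat M_{1/2},L_1)+\varepsilon$, with $C$ depending only on $C_0,c_0$. This fixes $C_1$, and both conclusions hold for large $k$, a contradiction. ∎

## 4. Randomized shifts across a strip

### 4.1. Coordinates and partition functions

Put $v=\sqrt{2\mu}$ and $\nu=v^{-2}\le1$. All constants in this section are uniform in $\nu$. Define
$$\mathcal G(x,s;y,t)=v^2e^{v^4(t-s)}G_\mu\big((vx,v^3s),(vy,v^3t)\big).\tag{11}$$
By scaling and Girsanov's theorem, this is the Wick-ordered Green function, in a standard white noise, of a path $(b,\upsilon)$. Here $b$ is a standard Brownian motion, and $\upsilon$ is an independent one with drift $1$ and variance $\nu^2$.

Equivalently, run $\upsilon$ from $s$ until its last visit to $t$, at time $\tau$. Let $b$ be a bridge from $x$ to $y$, and weight the path by the one-dimensional heat kernel $q(y-x,\tau)$.

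We allow a path to feel the noise only during a set of *active* times. Let $X$ be the occupation measure of the active part, and let $\mathsf l$ be the occupation density of $\upsilon$ over the active times. Put
$$\mathsf a=\tau^{1/6}\|\mathsf l\|_4^{4/3}.$$
A finite path measure $\mathsf m$ is *admissible* if $\mathsf a<\infty$ and if $b$ is a Brownian bridge given its endpoints, $\tau$, $\upsilon$ and the active set.

Take finite families of disjoint rectangles $A$ that refine and exhaust the plane as $n\to\infty$. We choose them not to cross the horizontal lines under discussion. For an event $\mathcal F$ of paths, let
$$Z_n(\mathcal F)=\int_{\mathcal F}\exp\sum_A\frac{\xi(A)X(A)-\frac12X(A)^2}{|A|}\,d\mathsf m,\qquad\alpha_n=\sum_A\frac{X(A)X'(A)}{|A|}\ge0,$$
where the prime marks a second path. This is the martingale of QRV in a Haar basis, and $\mathbb EZ_n(\mathcal F)^2=\iint_{\mathcal F^2}e^{\alpha_n}$. Let $Z$ be its limit. The estimates below are proved at finite $n$, uniformly, and pass to the limit.

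**Lemma 15.** *If $\mathsf m$ is admissible, has mass at most one, and has $\mathsf a\le K$, then $\iint e^{\lambda\alpha_n}\le2e^{C\lambda^2K^2}$ for $\lambda\ge0$.*

*Proof.* Let $\rho_k$ be the density of $\int X^{\otimes k}d\mathsf m$. Then $\iint\alpha_n^k$ is the squared norm of a projection of $\rho_k$. To bound $\|\rho_k\|_2$, we may condition on everything but the bridge, by Minkowski's inequality.

Let $p_{\mathbf s}$ be the joint density of $b(s_1),\dots,b(s_k)$. Then $\|p_{\mathbf s}\|_2^2\le\sqrt\tau\prod u_i^{-1/2}$, where $u_0,\dots,u_k$ are the gaps into which the $s_i$ divide $[0,\tau]$. Disintegrate active time over the levels of $\upsilon$. Jensen's and Hölder's inequalities, followed by the Dirichlet integral, give
$$\|\rho_k\|_2^2\le\int\prod_i\mathsf l(\upsilon(s_i))\,\|p_{\mathbf s}\|_2^2\,d\mathbf s\le\Big(\int\mathsf l^4\Big)^{k/3}\Big(\int\|p_{\mathbf s}\|_2^3\,d\mathbf s\Big)^{2/3}\le(C\mathsf a)^k\sqrt{k!}.\tag{12}$$
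Finally, $\sum x^k/\sqrt{k!}\le2e^{x^2}$. ∎

Truncating $\mathsf a$ shows that $Z_n\to Z$ in $L^1$ for every admissible measure. The limit does not depend on the rectangles, since the truncations have chaos expansions with kernels $\rho_k$.

**Lemma 16.** *Suppose that $\mathsf a\le K$ on $\mathcal F$, and let $A=K^2+\log(2|\mathsf m|/\mathsf m(\mathcal F))$. For $u\ge1$,*
$$\mathbb P\big(Z(\mathcal F)\le\mathsf m(\mathcal F)e^{-CuA}\big)\le e^{-u^2}.$$

*Proof.* We use Talagrand's argument, as in Carmona and Hu (2002). Normalize so that $\mathsf m(\mathcal F)=1$, and let $\langle\cdot\rangle$ denote the average over two independent polymers. By Lemma 15, both $\mathbb EZ_n^2$ and $\mathbb E[Z_n^2\langle e^{\alpha_n}\rangle]$ are at most $e^{CA}$.

By Paley–Zygmund and Markov, with probability at least $e^{-CA}$ we have both $Z_n\ge\frac12$ and $|\nabla\log Z_n|^2=\langle\alpha_n\rangle\le CA$. Since $\log Z_n$ is convex, it is at least $-\log2$ minus $\sqrt{CA}$ times the distance to this set. Gaussian isoperimetry bounds that distance. ∎

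**Lemma 17.** *Let $\tilde Z$ be obtained from $Z$ by shrinking the active set. Then $\mathbb E[Z/\tilde Z]\le1$, and $\mathbb EZ^\lambda\le\mathbb E\tilde Z^\lambda$ for $0<\lambda\le1$.*

*Proof.* The variable $\tilde Z_n$ is increasing in each $\xi(A)$, and $X\ge\tilde X$. So for decreasing $\phi\ge0$, the shift formula gives
$$\mathbb E[Z_n\phi(\tilde Z_n)]=\int\mathbb E\phi\big(\tilde Z_n(\xi+X)\big)\,d\mathsf m\le\mathbb E[\tilde Z_n\phi(\tilde Z_n)].$$
Take $\phi(z)=1/z$ for the first claim. For the second, take $\phi(z)=z^{\lambda-1}$ and use Hölder's inequality. ∎

**Lemma 18 (Thin strips).** *Suppose that $\mathsf m(\tau+\|\mathsf l\|_8\ge u)\le e^{N-\sqrt u/N}$ for all $u\ge0$, and that $\mathsf m(\mathcal F)\ge e^{-N}$. Let $\Sigma$ be a finite union of horizontal strips of total height $|\Sigma|\le N^{-1500}$. Let $Z'$ be the conditional expectation of $Z$ given the noise outside $\Sigma$. Then $Z(\mathcal F)\ge Z'(\mathcal F)/4$ with probability at least $1-C/N$.*

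*Proof.* The variable $Z'$ is the partition function in which times spent in $\Sigma$ are inactive. Let $\mathcal F_u=\mathcal F\cap\{\tau+\|\mathsf l\|_8<u\}$, on which $\mathsf a\le u^{3/2}$. Lemma 16 gives $Z'(\mathcal F_{N^6})\ge e^{-N^{20}}$ with the required probability. By Markov's inequality, we may then replace $\mathcal F$ by $\mathcal F_{N^{50}}$, losing at most half of $Z'$.

Let $\alpha^\Sigma_n$ be the part of $\alpha_n$ that comes from $\Sigma$. For the part of the path in $\Sigma$, Hölder's inequality gives $\mathsf a\le N^{75}|\Sigma|^{1/6}\le1/\lambda$, where $\lambda=N^{160}$. Let $\langle\cdot\rangle$ refer to $Z'$. By Lemma 15 and Cauchy–Schwarz,
$$\mathbb E\big[Z_n'^2\langle e^{\lambda\alpha_n^\Sigma}\rangle\big]\le e^{CN^{150}}.$$
So, with the required probability,
$$\langle e^{\alpha_n^\Sigma}\rangle\le\langle e^{\lambda\alpha_n^\Sigma}\rangle^{1/\lambda}\le1+1/N.$$
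The conditional variance of $Z_n/Z_n'$ is $\langle e^{\alpha_n^\Sigma}\rangle-1$. Apply Chebyshev's inequality. ∎

The total local time of $\upsilon$ at any level is dominated by a mean one exponential variable, and $\upsilon$ backtracks a distance $y$ with probability at most $e^{-2y}$. If $\upsilon$ is run until its last visit to a level at distance $r\ge1$, Minkowski's inequality therefore gives
$$\mathbb P(\tau+\|\mathsf l\|_8>u)\le Ce^{-c\sqrt{u/r}}.\tag{13}$$

### 4.2. Cutting and gluing

A *crossing* of $(s,t)$ is the part of $\upsilon$ between its first visit to $t$ and its last earlier visit to $s$. Its law is invariant under reversing time and reflecting the strip. This holds without drift by Williams (1974), and the drift only reweights a crossing by a function of its duration.

Let $\mathcal Z_{s,t}(I,I')$ be the partition function of crossings of $(s+1,t-1)$, where $b$ starts from Lebesgue measure on $I$ and is required to end in $I'$. It depends only on the noise in that strip. Let $H_{s,t}(x,y)=\log\mathcal Z_{s,t}(I,I')$, where $I\ni x$ and $I'\ni y$ are unit cells with integer endpoints. On cell boundaries take the maximum.

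For $s<u<t$ with gaps at least $4$, a crossing of $(s+1,t-1)$ splits into three independent parts:

- a crossing of $(s+1,u-1)$;
- a *connector*, from the first visit to $u-1$ to the last visit to $u+1$;
- a crossing of $(u+1,t-1)$.

The duration of the connector and its reciprocal have exponential tails. So its horizontal displacement has density at most $Ce^{-2c|z|}$. With this $c$, put $J(x,y)=-c|x-y|$. The path in $\mathcal G$ splits in the same way into a connector, a crossing and a connector.

**Proposition 19.** *Let $N\ge(t-s)+|x-y|$. With probability at least $1-1/N$, the following hold up to additive errors $C\log^CN$:*
$$H_{s,u}H_{u,t}(x,y)\le H_{s,t}(x,y)\le H_{s,u}JH_{u,t}(x,y),$$
$$H_{s,t}(x,y)\le\log\mathcal G(x,s;y,t)\le JH_{s,t}J(x,y).$$

*Proof.* By Lemma 16, all these quantities are at least $-N^C$ with high probability. By first moments, only polynomially many intermediate cells then matter.

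For the upper bounds, make the connectors inactive and apply Lemma 17. The resulting $\tilde Z$ is an integral of crossing partition functions against connector densities. Bound the sum over cells by its largest term.

For the first lower bound, fix equal or adjacent intermediate cells $I_1,I_2$. Let $N'$ be a large power of $N$, and let $\varrho=N'^{-1501}$. Let $\Sigma$ consist of the strips over $(u-1-\varrho,u-1)$ and $(u+1,u+1+\varrho)$. Let $\mathcal F$ be the event that the connector goes from $I_1$ to $I_2$ and that its height stays in $(u-1-\varrho,u+1+\varrho)$. The height condition has probability at least $\varrho^2$, by gambler's ruin. By (13) and Lemma 18 with $N'$,
$$Z\ge Z(\mathcal F)\ge Z'(\mathcal F)/4.$$

Once the noise in $\Sigma$ is removed, the three parts of the path feel disjoint regions. Hence
$$Z'(\mathcal F)=\int_{I_1\times I_2}\mathcal Z'_{s,u}(I,dz)\,Z_c(z,z')\,\mathcal Z'_{u,t}(dz',I'),$$
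with independent factors, where $Z_c$ is the partition function of the restricted connector. By (13), the connector paths with $\mathsf a\le\log^C(1/\varrho)$ still have mass at least $\varrho^C$. So by Lemma 16, for each $z,z'$ we have $Z_c(z,z')\ge e^{-C\log^CN}$ with probability at least $1-1/N'$.

By Fubini's theorem, with probability at least $1-2/N'$ this bound holds on half the mass of the other two factors. Markov's inequality gives $\mathcal Z_{s,u}(I,I_1)\le N'\mathcal Z'_{s,u}(I,I_1)$ with probability at least $1-1/N'$, and likewise for the second crossing. A union bound over $I_1,I_2$ finishes this case.

For $\mathcal G$, argue in the same way. Keep the first connector below $s+1+\varrho$ and the second above $t-1-\varrho$. ∎

**Lemma 20.** *Let $z$ be the fundamental solution of $\partial_tz=\frac12\partial_x^2z+z\xi$. For fixed $s,t$ and bounded intervals $I,I'$, as $\nu\to0$,*
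$$\mathcal Z_{s,t}(I,I')\to Z^0=\iint_{I\times I'}z(x,s+1;y,t-1)\,dx\,dy\qquad\text{in }L^1.$$

*Proof.* This is the crossing version of the limit theorem of QRV. Restrict to vertical paths that have $\|\mathsf l\|_8\le K$ and stay within $\sqrt\nu$ of unit speed motion. By (13), this costs a fraction $\eta$ of the mass, where $\eta$ is small for large $K$ and small $\nu$. Let $\rho_k$ and $\rho_k^0$ be the chaos kernels of the restricted $Z$ and of $Z^0$.

The Green function of $\upsilon$ is $\min(1,e^{2y/\nu^2})$. So Kac's moment formula gives $\mathbb E\prod\mathsf l(y_i)\le1+o(1)$ when the levels $y_i$ are separated from each other and from the boundary. On that set, $\limsup\rho_k\le\rho^0_k$, with Gaussian domination in the horizontal variables. The remaining set $A$ of levels contributes $O(|A|^{1/6})$ to $\|\rho_k\|_2^2$, by the proof of (12).

Summing over $k$ with (12) gives $\limsup\|Z\|_2\le\|Z^0\|_2$. Every weak limit of $\rho_k$ is at least $(1-\eta)\rho_k^0$, so $\liminf\mathbb EZZ^0\ge(1-\eta)\|Z^0\|_2^2$. Hence $\limsup\|Z-Z^0\|_2^2\le2\eta\|Z^0\|_2^2$. ∎

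## 5. Induction over scales

### 5.1. The hypotheses

For $\vartheta=(\vartheta_0,\vartheta_1,\vartheta_2)$ near $\vartheta^*=(-\frac1{24},2^{-1/3},2^{1/3})$, let
$$H_s^\vartheta(x,y)=\frac{H_{0,s}(\vartheta_2s^{2/3}x,\vartheta_2s^{2/3}y)-\vartheta_0s}{\vartheta_1s^{1/3}},\qquad|\vartheta|_s=s^{2/3}|\vartheta_0|+|\vartheta_1|+|\vartheta_2|.$$
By Lemma 14, when $|\vartheta-\vartheta'|_s$ is small,
$$d(H_s^{\vartheta'},L_1)\le Cd(H_s^\vartheta,L_1)+C|\vartheta-\vartheta'|_s.\tag{14}$$

Fix a large power of two $r_0$, and let $r_1=r_0^8$ and $\delta_s=\delta_*\min\{1,(r_1/s)^c\}$. We construct $\vartheta(s)$ for powers of two $s\ge r_0$, with $\vartheta(s)=\vartheta^*$ for $s\le r_1$.

For tail bounds we keep the units $a_s=\vartheta_1^*s^{1/3}$ and $b_s=\vartheta_2^*s^{2/3}$. Let $\bar H_s$ be the kernel in these units, centred by $\vartheta_0(s)s$. Let
$$Y_s(j)=\Big(e^{-\vartheta_0(s)s}\,\mathcal Z_{0,s}\big([0,b_s],[jb_s,(j+1)b_s]\big)\Big)^{1/a_s}.$$
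The hypotheses at scale $s$ are:

- **(I1)** $d(H_s^{\vartheta(s)},L_1)\le\delta_s$ and $|\vartheta(s)-\vartheta(s/2)|_s\le C_2\delta_s$.
- **(I2)** $\sum_je^{2B|j|}\,\mathbb EY_s(j)\le e^{B^2+3B}$.
- **(I3)** $\mathbb E\exp\big([\bar H_s(x,y)+(x-y)^2]_-^{\kappa}\big)\le1+\mathbb E\exp(TW_-^\kappa)$ for $|x-y|\le2B$.

Here $\kappa\in(0,1)$ is smaller than the reciprocal of the exponent $C$ in Proposition 19, and $B$ is a large absolute constant. The landscape satisfies the analogues of (I2) and (I3) with strict inequality.

The remaining constants are chosen in the order $C_2,c,\delta_*,r_0,\nu_0$. Since $\delta_*$ comes after $c$, (I1) lets us assume that $|\vartheta(s')-\vartheta(s)|_s$ is as small as we wish for all $s'\ge s$.

**Lemma 21.** *There are absolute constants $C_0,c_0,c_1>0$ with the following property. Suppose that (I1)–(I3) hold for $r_0\le s\le r$, where $r\ge r_1$. Define $M_t$ by $\hat M_t=H_{2rt}^{\vartheta(r)}$. Then $M$ is an $\varepsilon$-model for every $\varepsilon\ge r^{-c_1}$.*

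*Proof.* Property (M1) follows from the reversal symmetry of crossings. We prove (M3) and (M4) at scales $s\in[\sqrt r,r]$, and (M2) at scales $s\in[r^{3/4},r]$.

**(M3).** Cut a strip of height $s$ into $n\le\sqrt s$ equal strips, where $n$ is a power of two, and make the connectors inactive. Apply Lemma 17 with $\lambda=1/a_{s/n}$, and use subadditivity of $z^\lambda$ over cells of width $b_{s/n}$. In the weighted sum of (I2), each connector costs a factor $Ce^{2B}$. So the weighted sum for the long strip, taken with this exponent and these cells, is at most
$$e^{n(B^2+CB)}.\tag{15}$$
Put $\beta=Bn^{1/3}$. By Markov's inequality, except with probability $Ce^{-n-\ell}$,
$$\bar H_s(x,y)\le\ell+\beta^2(1+C/B)-2\beta|x-y|\qquad\text{for all }|x|\le1\text{ and all }y.$$
For $B\le|x-y|\le s^{1/6}$, choose $\beta$ within a factor $2^{1/6}$ of $|x-y|$. The right side is then at most $\ell-0.95(x-y)^2$. For larger distances, the largest of these choices gives $\ell-0.95s^{1/6}|x-y|$. Distances below $B$ are absorbed in $\ell$.

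For the lower bound, use the same $n$ and glue along a straight line by Proposition 19. This gives
$$\bar H_s(x,y)\ge-(x-y)^2-n^{-1/3}\sum_{i\le n}X_i-Cn^{2/3},$$
apart from a gluing error with a stretched exponential tail. The $X_i$ are independent, with tails bounded by (I3) uniformly in $B$. Since $n^{2/3}\le2(x-y)^2/B^2$, the bound follows for large $B$.

**(M4).** Let $\Xi_s(u)$ be the fractional moment defined like $\mathbb EY_s$, but for all paths that start in $[0,b_s]$ and reach $|b|\ge ub_s$. Put $A_s=1\vee\sup_{u\ge0}e^u\,\Xi_s(u)$. First moments give $\log A_{r_0}\le Cr_0^{2/3}$.

To pass from $s$ to $2s$, cut in the middle as above. The exponent is multiplied by $2^{-1/3}$, which we handle by Jensen's inequality. The distance to be reached is $u'=2^{2/3}u$ cells. There are two cases.

- An endpoint of one of the two crossings is beyond $u'/10$. By (I2), these paths contribute at most $Ce^{-u}$.
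- Otherwise there are $O(u^3)$ choices of cells, and a crossing or the connector travels $0.85u'$. Each choice contributes at most $C(A_se^{-0.85u'})^{2^{-1/3}}$.

Since $0.85\cdot2^{1/3}>1$, we get $A_{2s}\le CA_s^{4/5}$. So $A_s\le C$ for $s\ge r_0^4$.

Now let $M^i$ use the original noise over the $\ell/2$-neighbourhood of $I_i$, and fresh noise elsewhere. Paths that stay over that neighbourhood contribute equally to $M$ and $M^i$. By Markov's inequality, the other paths have normalized free energy below $-c_0\ell$, with the required probability. The logarithm of a sum of two terms is within $\log2$ of the larger logarithm, so (M4) follows.

**(M2).** Use the units of scale $s$, and write $K_{[a,b]}$ for the normalized kernel of a time interval. Let $u\asymp r^{-c'}$ be dyadic, with $c'$ a small absolute constant. For $R\ge u^{-1/40}$, the bound $\mathbb E(fKg)_+\le CR$ suffices; it follows from (15) with $n=2$. So let $R\le u^{-1/40}$.

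By Proposition 19, $(fK_{[0,2]}g)_+$ lies between $(fK_{[0,1]}g')_+$ and $(fK_{[0,1]}Jg')_+$, where $g'=K_{[1,2]}g$. This holds up to an error $s^{-1/4}$ and an event of superpolynomially small probability.

Consider the pairs $(fK_{[0,1-w]},g')$ for $w=1,\frac12,\dots,u$. By Proposition 19, passing from $w$ to $w/2$ lies between attaching a kernel $K$ and attaching $JK$. The slope of $J$ exceeds that of $\psi$, so $JK$ and $JKJ$ obey the upper bound (5). The proof of Lemma 7 uses only that upper bound and the lower bound of (M3). It therefore gives $e_u\le u^{1/4}$ for these pairs.

One more use of Proposition 19 and (M3) places both $(fK_{[0,1]}g')_+$ and $(fK_{[0,1]}Jg')_+$ within $Cu^{1/4}$ of $m_u$. ∎

### 5.2. Closing the induction

**Proposition 22.** *There is $\nu_0>0$ such that (I1)–(I3) hold at all scales for $\nu\le\nu_0$. Moreover, $\vartheta(s)$ converges to a limit $\vartheta=\vartheta^\nu$, and*
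$$d(H_s^{\vartheta},L_1)+|\vartheta-\vartheta(s)|_s\le Cs^{-c}$$
*for all powers of two $s\ge r_0$, uniformly in $\nu\le\nu_0$. As $\nu\to0$, $\vartheta^\nu\to\vartheta^*$.*

*Proof.* **Initial scales.** First consider the limit $z$ of Lemma 20. By Wu (2023), $\log z$ normalized by $\vartheta^*$ converges in law to $\mathcal L$, locally uniformly. By Corwin and Ghosal (2020a, b), both tails of its one-point law are at most $Ce^{-ca^{3/2}}$, uniformly over times at least one.

The upper tail extends to integrals over two cells of width $b_s$. Indeed,
$$z(0,-s;0,2s)\ge\inf_{x}z(0,-s;x,0)\cdot\iint z(x,0;y,s)\,dx\,dy\cdot\inf_{y}z(y,s;0,2s),$$
where $x,y$ range over $[0,b_s]$. The three factors are independent, and the normalized logarithms of the infima are tight. Shear invariance gives the parabolic decay for the other cells. Jensen's inequality gives the lower tail for unit cells.

So (I1)–(I3) hold for $z$, with strict inequalities, at all $s\ge r_0$ once $r_0$ is large. By Lemma 20, they hold at the finitely many scales $s\le r_1$ when $\nu$ is small. The uniform integrability needed here comes from first moments and Lemma 16.

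**From $r$ to $2r$.** By (I1) and (14), the model of Lemma 21 satisfies (1) with $\delta=C_3\delta_r$. Here $C_3$ depends only on $C_2$, provided $c\le1/200$.

Take $C_2$ to be a large multiple of $C_1$, and $\eta$ a small multiple of $1/C_3$. Let $k$ be given by Theorem 5, and set $c=\min(c_1/k,1/200)$. For small $\delta_*$ and large $r_0$, we have $\delta\le1/k$ and $\delta^k\ge r^{-c_1}$ for all $r\ge r_1$. Theorem 5 then provides $\theta$ with
$$|\theta|\le2C_1\delta_r,\qquad d(M_1,L_1^\theta)\le\eta C_3\delta_r.$$
Absorbing $\theta$ into the normalization defines $\vartheta(2r)$ and gives (I1).

By (15) with $n=2$,
$$\sum_je^{2^{2/3}\cdot2B|j|}\,\mathbb E\,Y_{2r}(j)^{2^{1/3}}\le C(B).$$
Next, let $X$ be the negative part in (I3) at scale $2r$. Gluing at the midpoint gives $X\le2^{-1/3}(X'+X'')+1$ plus the gluing error, where $X',X''$ are independent and obey (I3). Hence $\mathbb E\exp(2^{\kappa/6}X^\kappa)\le C$.

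So the quantities in (I2) and (I3) at scale $2r$ are uniformly integrable and uniformly summable, with absolute constants. By (I1), the underlying laws are as close as we wish to those for the landscape. This restores (I2) and (I3).

**The limit.** Sum (I1) and use (14). The limit $\vartheta^\nu$ is determined by the model and lies within $C\delta_*/c$ of $\vartheta^*$. As $\nu\to0$, we may take $\delta_*$ arbitrarily small. ∎

## 6. Proofs of the main theorems

Let $r\to\infty$ through real values, allow $\nu\le\nu_0$ to vary with $r$, and normalize everything by $\vartheta^\nu$ at scale $r$. The errors in Proposition 19 vanish after normalization.

**Arbitrary lengths.** Write $K=H_r^\vartheta$. Split $r$ into distinct powers of two, each at least $r_0$, and a remainder in $[r_0,2r_0)$. Apply Proposition 19 at the cuts. Use (I2) and (I3) on the dyadic pieces, and first moments and Lemma 16 on the remainder. Summing the geometric series gives
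$$K(x,y)\le\Lambda\log(3+|x|)-|x-y|\quad\text{for all }x,y,\qquad K(x,x)\ge-\Lambda_x,\tag{16}$$
where $\Lambda$ and each $\Lambda_x$ are tight.

We claim that, for finitely supported $f,g$, both $fKg$ and $fJKJg$ converge in law to $fL_1g$. Fix a large $m_0$. Write $r=m2^j+r'$ with $m_0\le m\le2m_0+1$ and $2^j\le r'<2^{j+1}$. By Proposition 19, both quantities lie between the product of these $m+1$ kernels and the same product with factors $J$ inserted.

By Proposition 22, we may replace the first $m$ kernels by landscapes, one at a time. The factors $J$ disappear in the limit, because their slope diverges and the landscape is continuous. By (16) at scale $r'$, the effect of the last kernel tends to zero in probability as $m_0\to\infty$. This proves the claim.

Since $K\le JKJ$ and the two have the same one-point limit, their difference at any fixed point tends to zero in probability. By Proposition 19, the normalized $\log\mathcal G$ therefore differs from $K$ by $o(1)$ in probability.

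**Proof of Theorem 2.** By isometry invariance, take $p=0$ and $q=(0,v^3r)$. We have shown that
$$\frac{\log\mathcal G(0,0;0,r)-\vartheta_0r}{\vartheta_1r^{1/3}}\xrightarrow{\ d\ }TW$$
whenever $r=|p-q|/v^3\to\infty$ and $\nu\le\nu_0$. By (11), this is the theorem with
$$\mu_0=\frac1{2\nu_0},\qquad\gamma_\mu=v-\frac{\vartheta_0}{v^3},\qquad\sigma_\mu=\frac{\vartheta_1}v.$$
The asymptotics follow from $\vartheta^\nu\to\vartheta^*$. ∎

**Proof of Theorem 3.** Let $\mathcal M$ be a subsequential limit of the normalized $\log\mathcal G$ on a countable dense set of coordinates containing the given ones. It is also the limit of the normalized kernels $H$. So it has three properties:

- its increments over disjoint time intervals are independent;
- it satisfies the reverse triangle inequality, by Proposition 19;
- $f\mathcal M(\cdot,s;\cdot,t)\overset d=fL_{t-s}$ for every finitely supported $f$, by the claim above.

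Dauvergne and Zhang (2024, Theorem 1.3) show that a family of random operators on finitely supported profiles is driven by a directed landscape if it has KPZ fixed point marginals, has independent increments, is monotone and commutes with vertical shifts. The three properties give these conditions for $f\mapsto f\mathcal M(\cdot,s;\cdot,t)$. So $\mathcal M\overset d=\mathcal L$, which is the theorem with $\chi=\vartheta_2/v$.

Finally, the point $(\chi n^{2/3}y,n)$ is at distance $n+\frac12\chi^2y^2n^{1/3}+o(1)$ from the origin. By Theorem 2, the limit at that point has the law of $TW-\gamma_\mu\chi^2y^2/(2\sigma_\mu)$. It also has the law of $TW-y^2$. Hence $\chi^2=2\sigma_\mu/\gamma_\mu$. ∎
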